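# Physical measures and the coincidence of attractors for generic partially hyperbolic diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider attracting sets with a strong unstable bundle and make no assumption on the complementary bundle. For a $C^1$-generic diffeomorphism, such a set carries finitely many physical measures, and their basins cover almost all of the trapping region. The Milnor, statistical and minimal attractors coincide. This proves Palis' finitude conjecture and solves Ilyashenko's coincidence problem for $C^1$-generic partially hyperbolic attracting sets, in every dimension. We also prove a rigidity theorem for Gibbs $u$-states of $C^r$-generic diffeomorphisms, $2\le r\le\infty$. The main tool shows that a single perturbation can imitate independent noise for all Gibbs $u$-states at once.

## 1. Introduction

Let $M$ be a closed manifold of dimension $d$. An open set $U$ is *trapping* for a diffeomorphism $f$ if $f(\overline U)\subset U$. Put $e_n(x)=\frac1n\sum_{l<n}\delta_{f^lx}$. A measure $\mu$ is *physical* if its *basin* $\{x:e_n(x)\to\mu\}$ has positive volume. There are three classical attractors in $U$:

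- the *Milnor attractor* is the smallest closed set containing $\omega(x)$ for almost every $x\in U$;
- the *statistical attractor* is the smallest closed set supporting all limits of $e_n(x)$ for almost every $x\in U$;
- the *minimal attractor* is the smallest closed set supporting all limits of $\int_Ue_n(x)\,dx$.

Ilyashenko asked whether these coincide for generic systems (see [FHKO, Problem 1.1]). Palis [P] conjectured that a dense set of systems have finitely many attractors, which carry physical measures whose basins have full volume.

Fix a nonempty open set $U\subset M$, possibly $M$ itself, and an integer $1\le u<d$. Let $\mathcal{PH}$ be the open set of $f\in\mathrm{Diff}^1(M)$ for which $U$ is trapping and $\Lambda_f=\bigcap_{n\ge0}f^n(U)$ has a dominated splitting $E^u\oplus E^{cs}$, with $E^u$ uniformly expanded and of dimension $u$. Nothing more is assumed about $E^{cs}$.

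A *quasi-attractor* is a chain transitive compact invariant set with a basis of trapping neighbourhoods. Gibbs $u$-states, called $u$-states below, are recalled in §2.

**Theorem A.** *For $f$ in a residual subset of $\mathcal{PH}$ there are only finitely many ergodic $u$-states $\mu_1,\dots,\mu_s$. Their supports $Q_i$ are disjoint, and the following hold.*

1. *Each $\mu_i$ is hyperbolic, and its splitting into unstable and stable spaces is dominated.*
2. *Each $Q_i$ is a quasi-attractor and a homoclinic class. Every strong unstable leaf in $Q_i$ has a dense orbit in $Q_i$.*
3. *Each $\mu_i$ is physical. For almost every $x\in U$ there is $i$ with $e_n(x)\to\mu_i$ and $\omega(x)=Q_i$.*
4. *The Milnor, statistical and minimal attractors in $U$ all equal $Q_1\cup\dots\cup Q_s$. This set is Lyapunov stable.*

In particular, a $C^1$-generic transitive diffeomorphism with a strong unstable bundle has one physical measure, with full support and a basin of full volume.

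If a dominating bundle $F$ has only positive exponents for $\mu$, we call $\mu$ *$F$-Gibbs* when its conditional measures on the unstable manifolds $W^F$ tangent to $F$ are absolutely continuous.

**Theorem B.** *Let $2\le r\le\infty$. There is a $C^r$-residual set $\mathcal D^r\subset\mathcal{PH}\cap\mathrm{Diff}^r(M)$ with the following property. Let $\mu$ be an ergodic $u$-state of $f\in\mathcal D^r$, and let $F\oplus E$ be a dominated splitting over its support such that the exponents of $\mu$ on $F$ are positive. Then $\mu$ is $F$-Gibbs.*

So if $E^{cs}$ is a dominated sum of line bundles and a contracted bundle, every $u$-state of a $C^r$-generic map is an SRB measure. For a $C^r$-generic transitive Anosov diffeomorphism, every strong unstable foliation has a unique $u$-state.

**Corollary C.** *There is a $C^1$-open and dense set $\mathcal O\subset\mathcal{PH}$ on which every ergodic $u$-state is hyperbolic. Every map in $\mathcal O\cap\mathcal D^r$ has finitely many hyperbolic SRB measures whose basins cover almost all of $U$.*

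### Previous results

*Coincidence of attractors.* Foryś-Krawiec, Hantáková, Kowalewski and Oprocha [FHKO] proved it for $C^0$-generic interval maps. Okunev [O] proved that the Milnor and statistical attractors coincide for generic circle skew products over Anosov diffeomorphisms.

*Physical measures.* Finiteness and full basins are known under sign hypotheses on the centre exponents [BoV, ABV, MCY, HYY, CM]. Generic results cover hyperbolic attractors [Q], partially hyperbolic surface endomorphisms [Ts], and certain systems with compact one-dimensional centre leaves [VY].

*Topological results.* For one-dimensional centre, Crovisier, Potrie and Sambarino [CPS] proved generic finiteness of quasi-attractors. Minimality of strong unstable laminations is studied in [ACW, CP], again for one-dimensional centre.

*Rigidity.* Theorems showing that $u$-states are SRB, with one expanding centre direction and a non-integrability hypothesis, appear in [K, ALMS, EPZ].

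To my knowledge, Theorem A(3) is new even for one-dimensional centre, and finiteness of quasi-attractors is new for higher-dimensional centre. We do not treat attractors without a strong unstable bundle, and Theorem A is proved only in the $C^1$ topology.

### Method

We perturb $f$ randomly and independently in many tiny cells. An unstable disc crosses so many cells that its statistics concentrate around their mean, with a superpolynomially small probability of failure. Polynomially many discs approximate all the others. Hence one perturbation works for all $u$-states (§3).

This gives Theorem B by a zero-noise argument, in the spirit of [CY]. It also lets us carry two ideas from conservative dynamics over to $u$-states: the removal of zero exponents [SW, BB], and the exchange of Oseledets directions due to Mañé and Bochi–Viana [BV]. An induction on dominated splittings then proves Theorem A.

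## 2. Background

A splitting $F\oplus E$ has *index* $p$ if $F$ dominates $E$ and $\dim F=p$. Exponents are ordered $\lambda_1\ge\dots\ge\lambda_d$. The function
$$L_p(f,\mu)=\int(\lambda_1+\dots+\lambda_p)\,d\mu=\inf_n\frac1n\int\log\|\wedge^pDf^n\|\,d\mu$$
is upper semicontinuous. For compact $V$, let $\Lambda(f,V)$ be the maximal invariant subset of $V\cap\Lambda_f$.

### 2.1. Gibbs $u$-states

A *$u$-state* is an invariant probability on $\Lambda_f$ whose entropy along the strong unstable lamination equals $\int\log|\det Df|_{E^u}|\,d\mu$. Let $G(f)$ be the set of $u$-states. We use the following facts [CYZ, HYY, Y].

- **(G1)** $G(f)$ is nonempty, compact and convex, and contains almost every ergodic component of its elements. It is upper semicontinuous in $f\in\mathcal{PH}$.
- **(G2)** For almost every $x\in U$, and for almost every $x$ in any strong unstable leaf, all limits of $e_n(x)$ lie in $G(f)$.
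- **(G3)** If $f$ is $C^2$, the $u$-states are the $E^u$-Gibbs measures of Pesin and Sinai [PS].

Let $G(f,V)$ be the set of $u$-states supported in $V$. Let $\mathcal V$ be the family of finite unions of closed balls from a countable base. For $1\le r\le\infty$, define $\mathcal D^r$ as the set of points at which all the maps $g\mapsto G(g,V)$, $V\in\mathcal V$, are $C^r$-continuous. It is residual, by semicontinuity.

If invariant measures of maps $g_k\to f$ converge to an ergodic measure $\mu$ of $f$, their ergodic decompositions converge to the point mass at $\mu$, because $\mu$ is extreme. This gives:

- **(G4)** If $f\in\mathcal D^r$, $\mu\in G(f)$ is ergodic and $g_k\to f$ in $C^r$, there are ergodic $\mu_k\in G(g_k)$ with $\mu_k\to\mu$ and $\operatorname{supp}\mu_k\to\operatorname{supp}\mu$.

### 2.2. Hyperbolic blocks

Let $K\subset\Lambda_f$ be compact and invariant, with a dominated splitting $F\oplus E$. Extend the bundles continuously to a neighbourhood. Fix $N\ge1$ and $a>0$, and put
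$$\varphi^u=\tfrac1N\log\|Df^{-N}|_F\|,\qquad \varphi^s=\tfrac1N\log\|Df^{N}|_E\|.$$
For a small compact neighbourhood $V$ of $K$, and $g$ in a small $C^1$-neighbourhood $\mathcal U$ of $f$, define
$$\mathcal B^u_H(g)=\Big\{x\in\Lambda(g,V):\sum_{l<n}\varphi^u(g^{-l}x)\le H-an\ \text{ for all }n\Big\}.$$
Define $\mathcal B^s_H(g)$ in the same way, with $\varphi^s$ and forward iterates. On these blocks the corresponding bundle is contracted at rate $e^{-a/2}$. The stable manifold theorem for dominated splittings [ABC, §8] therefore gives:

**(P1)** There is $r_H>0$, independent of $g\in\mathcal U$, such that $W^F(y)$ meets the stable manifold of $x$ transversally whenever $x\in\mathcal B_H^s(g)$, $y\in\mathcal B^u_H(g)$ and $\operatorname{dist}(x,y)<r_H$.

The blocks have large measure:

**(P2)** Suppose almost every ergodic component of an invariant measure $\mu$ on $K$ has $\int\varphi^u<-3a$. For each $\eta>0$ there is $H$ such that $\nu(\mathcal B_H^u(g))>1-\eta$ whenever $g\in\mathcal U$ is $C^0$-close to $f$, and $\nu$ is a $g$-invariant measure on $\Lambda(g,V)$ close to $\mu$. The same holds for $\varphi^s$.

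Indeed, for large $\ell$ the function $\zeta=(3a+\frac1\ell\sum_{l<\ell}\varphi^u\circ f^{-l})_+$ has $\mu$-integral, hence $\nu$-integral, less than $a\eta$. By the maximal inequality, all its backward averages are at most $a$ outside a set of measure less than $\eta$. This gives the block inequality with $H=O(\ell)$.

### 2.3. Gibbs measures

For a $C^2$ map, the conditionals of an $F$-Gibbs measure are equivalent to leaf volume. In particular, the support contains almost every leaf ([LY], [BDV, Ch. 11]). Absolute continuity of the stable lamination gives Hopf's criterion:

**(H)** Let $\mu$ be an ergodic hyperbolic SRB measure and $\nu$ an ergodic $F$-Gibbs measure. They have invariant full-measure sets of *typical* points with this property: if $W^F(y)$ meets $W^s(x)$ transversally for some $\nu$-typical $y$ and $\mu$-typical $x$, then $\mu=\nu$.

An *$F$-disc* is a $C^1$ disc of dimension $\dim F$ tangent to a narrow cone field around $F$. Iterate such a disc by maps $g_0,g_1,\dots$ that are $C^1$-close to $f$. Domination contracts the angle between tangent planes. So the Jacobians $J,J'$ along two nearby orbits $x_l,x_l'$ in the iterated disc satisfy
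$$|\log (J/J')|\le C+C\sum_l\big(\operatorname{dist}(x_l,x'_l)+\|Dg_l(x_l)-Dg_l(x'_l)\|\big),\tag{1}$$
where $C$ depends only on $C^1$ data.

The next lemma is a form of the construction in [PS, ABV].

**Lemma 2.1.** *Let $f$ be $C^2$ and let $\mu$ be an invariant probability on $K$. Assume that $F=E^u$, or that $\mu$ is ergodic with positive exponents on $F$. Let $V$ be a small neighbourhood of $K$. Suppose that $\mu$ is a limit of mixtures of measures*
$$\frac1{n\operatorname{vol}D}\sum_{l<n}(g_{l-1}\circ\dots\circ g_0)_*(\operatorname{vol}_D|_Y).$$
*Here $D$ is an $F$-disc that is an intrinsic ball of small radius $\sigma$, and $Y$ is the set of its points whose first $n$ iterates stay in $V$. Assume that, uniformly, $n\to\infty$, $|\log\sigma|/n\to0$ and $g_l\to f$ in $C^2$. Then $\mu$ is $F$-Gibbs.*

*Proof.* Choose $N,a$ so that (P2) applies, and fix $\eta>0$. Call $(z,l)$ good if $l\ge\eta n$, $\operatorname{dist}(z,\partial D)\ge\eta\sigma$, and the inequalities defining $\mathcal B^u_H$ hold along the backward orbit $z_l,\dots,z_0$. The proof of (P2), with the maximal inequality on $\mathbb Z$, shows that for large $H$ the good pairs eventually carry mass at least $1-C\eta$.

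There is $r=r(H)$ such that, for a good pair, the $r$-ball around $z_l$ in the iterated disc contracts exponentially under backward iteration. It avoids the boundary because $|\log\sigma|=o(n)$. It has bounded distortion by (1).

At each time choose a maximal $r$-separated set of good points. Their $r/2$-balls are disjoint, and their $r$-balls cover the good points. Thus the good part of the measure is at most $\int\operatorname{vol}_B\,d\tau(B)$, where $\tau$ is a measure on $r$-balls with mass at most $C(H)$.

Pass to the limit in the compact space of Lipschitz graphs. We obtain $\mu'\le\mu$, of mass at least $1-C\eta$, with $\mu'\le C\int\operatorname{vol}_B\,d\tau_\infty(B)$. The backward $f$-iterates of each limit disc $B$ stay tangent to the cone and shrink exponentially. So $B\subset W^F(x)$ for every $\mu$-regular point $x\in B$. Hence $\mu'$ vanishes on sets that are null on every leaf. Let $\eta\to0$. ∎

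### 2.4. Other quoted results

- **(Q1)** For a $C^1$-generic map, periodic orbits are hyperbolic, and $\overline{W^u(P)}$ has a basis of trapping neighbourhoods for each periodic orbit $P$. The chain class of $P$ is its homoclinic class. If $P,P'$ lie in one class and $\dim W^u(P')\ge\dim W^u(P)$, then $W^u(P')$ meets $W^s(P)$ transversally [CMP, BC, ABCDW].
- **(Q2)** A hyperbolic ergodic measure of a $C^1$ diffeomorphism whose hyperbolic splitting is dominated is a limit of hyperbolic periodic orbits, both weakly and for the Hausdorff distance between supports [C, Prop. 1.4].
- **(Q3)** Let $\sigma_1\ge\dots\ge\sigma_d$ denote singular values. A compact invariant set has a splitting of index $p$ if $\sigma_p(Df^n)/\sigma_{p+1}(Df^n)$ grows uniformly exponentially on it [BG].
- **(Q4)** Let $Z$ be a function of independent variables $\omega_j$. Suppose that for each $\omega$ there are $c_j(\omega)\ge0$ with $\sum_j c_j(\omega)^2\le v$ and $Z(\omega)-Z(\omega')\le\sum_{j:\,\omega_j\ne\omega'_j}c_j(\omega)$ for all $\omega'$. Then $\mathbb P(|Z-\operatorname{median}Z|\ge t)\le4e^{-t^2/4v}$. This is a standard form of Talagrand's convex distance inequality [Ta].

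## 3. A perturbation that imitates noise

### 3.1. The random models

Let $f\in\mathcal{PH}$ be $C^\infty$. We use a small parameter $\Delta$ and put
$$\rho=\Delta^{1/2},\qquad\delta=\Delta^3.$$
Choose a maximal $\Delta$-separated set of *sites* $x_j$, and let $B_j=B(x_j,3\Delta)$. The *cores* $B(x_j,\Delta)$ cover $M$. At most $N_d$ sites lie within $7\Delta$ of any point, where $N_d$ depends only on $d$. We use normal coordinates on each $B_j$.

Each site has a *height* $m_j\in\{0,\dots,m\}$, and a *tower* with floors $f^lB_j$ for $0\le l\le m_j$. It also has a random variable $\omega_j$. This consists of a coin, which is *on* with probability $q_j$, and an independent parameter $\theta$. The $\omega_j$ are independent.

A site is *active* if it is on, its floors are disjoint, and its tower meets the tower of no other site that is on. Define
$$g_\omega=f^{l+1}\circ h_{j,l}\circ f^{-l}\quad\text{on the floor }f^lB_j\text{ of an active site},$$
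and $g_\omega=f$ elsewhere.

To define $h_{j,l}$, fix a bump function $0\le b\le1$ supported in $B(0,3)$ and equal to $1$ on $B(0,2)$. Fix also a smooth $1$-periodic function $\psi$ with $|\psi'|\le2$ and $\psi(t)=-t$ for $|t|\le\frac14$. There are two models.

**Noise.** Here $m=0$, $q_j=\frac12$, and $\theta$ is uniform in $[0,1]^d$. For a fixed $s\ge3$,
$$h_{j,0}(z)=z+\Delta^s\,b(z/\Delta)\,\theta.$$

**Waves of amplitude $\varepsilon$.** Here $\theta$ is uniform in $\mathbb T^3$. Each site has covectors $\xi_1,\xi_2,\xi_3$, vectors $v_l$ and labels $i(l)\in\{1,2,3\}$, all bounded independently of $\Delta$. We set
$$h_{j,l}(z)=z+\delta\,b(z/\Delta)\,\psi\big(\xi_{i(l)}z/\delta+\theta_{i(l)}\big)\,v_l.$$
Write $|v|_l=|Df^l(x_j)v|$, and use the dual norm for covectors. We require $|v_l|_l\,|\xi_{i(l)}|_l\le\varepsilon$. Note that
$$Dh_{j,l}=I+b\,\psi'\,v_l\otimes\xi_{i(l)}+O(\Delta^2).$$

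In both models, for small $\varepsilon$ and $\Delta$, the map $g_\omega$ is a smooth diffeomorphism and
$$d_{C^0}(g_\omega,f)=O(\delta),\qquad d_{C^1}(g_\omega,f)\le C_0\varepsilon+o(1),\qquad \|g_\omega\|_{C^k}=O(\delta^{1-k})\quad(k\ge1).\tag{2}$$
Here $C_0$ depends only on $C^1$ data, and we put $\varepsilon=0$ for noise.

Say that $z$ *consults* $j$ if $\operatorname{dist}(z,f^lx_j)\le C_1\Delta$ for some $|l|\le2m$. For a suitable $C_1=C_1(f,m)$, the germ of $g_\omega$ at $z$ depends only on the sites that $z$ consults. There are boundedly many of these.

A *test function of order $A$* is a function $\Psi(z,\omega)\in[-1,1]$ with two properties. It is $\Delta^{-A}$-Lipschitz in $z$. It depends only on the points $z_l=g_\omega^lz$ and the derivatives $Dg_\omega(z_l)$ for $0\le l\le n$, where $n\le A|\log\Delta|$. Write $\overline\Psi(z)=\mathbb E\,\Psi(z,\cdot)$.

Put $\kappa=0$ if $m=0$, and $\kappa=\max_j q_j$ otherwise.

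**Theorem 3.1.** *There is $\varepsilon_0>0$, locally uniform in $f$ for the $C^1$ topology, such that the following holds if $\varepsilon\le\varepsilon_0$. Given at most $A$ test functions of order $A$, there is $\omega$ such that for each of them and for every $\nu\in G(g_\omega)$,*
$$\Big|\int\Psi(z,\omega)\,d\nu-\int\overline\Psi\,d\nu\Big|\le C\kappa+o(1).$$
*The constant $C$ depends only on $f$ and $m$. The term $o(1)$ tends to $0$ as $\Delta\to0$, with $A$ and the bounds of the model fixed.*

So the orbit of a $\nu$-random point has the statistics of a *fresh orbit*. By this we mean the orbit of a $\nu$-random point under an independently sampled map $g_{\omega'}$.

### 3.2. Unstable discs spread out

Take an adapted metric and a narrow cone field around $E^u$ on a small trapping neighbourhood of $\Lambda_f$. We call the $E^u$-discs in this neighbourhood *$u$-discs*. Every $g=g_\omega$ maps $u$-discs to $u$-discs and expands them by at least some $\lambda\in(1,2)$.

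Call an intrinsic ball of radius at most $r_0$ *full* if it avoids the boundary of the disc. If the cone is narrow and $r_0$ is small, full balls are graphs on which intrinsic and ambient distances differ by a factor less than $\sqrt\lambda$.

**Lemma 3.2.** *For small $\varepsilon_0$ and $\Delta$, the following hold for every $\omega$, every $u$-disc $D$ and every $l\ge0$.*

*(a) On a full ball in $g^lD$, the density of $g^l_*\operatorname{vol}_D$ varies by a factor of at most $\Delta^{-1/20}$.*

*(b) Let $Y\subset g^lD$. Suppose that each ball of radius $r$ centred in $Y$ is full and meets $Y$ in volume at most $\tau r^u$. Then $\operatorname{vol}_D(g^{-l}Y)\le C\Delta^{-1/20}\tau\operatorname{vol}D$.*

*Proof.* After $i$ backward iterates, two points of the ball are within $d_i=2r_0\lambda^{-i}$. By (2), their contribution to the sum in (1) is at most
$$O(d_i)+\min\{2C_0\varepsilon+o(1),\ O(d_i/\delta)\}.$$
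The total is $O(1)+(C\varepsilon+o(1))|\log\delta|$, with $C$ depending only on $C^1$ data. This proves (a).

For (b), take a maximal $r$-separated subset of $Y$. The $r$-balls around its points cover $Y$, and the $r/2$-balls are disjoint. Apply (a) in each $r$-ball and sum. ∎

Fix $t=O(|\log\Delta|)$ with $\lambda^t\delta^3\ge r_0$. Call a probability $\pi$ *spread* if it lives on the central $2\rho$-ball of a full ball of radius $4\rho$ and has density at most $\Delta^{-3/20}\rho^{-u}$. For such $\pi$, for every $\omega$ and small $\Delta$, we have
$$\pi\{y:g^ly\text{ consults }j\}\le\Delta^{1/4}\qquad(l\ge0),\tag{3}$$
$$\pi\{y:g^ly\in B(x,C\rho)\}\le\Delta^{1/4}\qquad(l\ge t,\ x\in M),\tag{4}$$
$$\pi\{y:\operatorname{dist}(g^iy,g^ly)<2\rho\}\le\Delta^{1/4}\qquad(l\ge t,\ 0\le i<l).\tag{5}$$
All three follow from Lemma 3.2(b) with $\tau=O(\Delta^{1/2})$. Use $r=\rho$ for (3), and $r=r_0$ for (4) and (5). For (5), suppose that two points $w,w'$ of a full ball are each within $2\rho$ of their images under $g^{i-l}$. Then
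$$\operatorname{dist}(w,w')\le4\rho+\lambda^{-1/2}\operatorname{dist}(w,w'),$$
so $\operatorname{dist}(w,w')=O(\rho)$.

Every ergodic $u$-state of $g$ is the limit of averaged iterates of volume on an unstable ball. Hence (5) also holds for every $u$-state and all $i<l$.

### 3.3. Proof of Theorem 3.1

Put $\Phi=\Psi-\overline\Psi$.

**Step 1: polynomially many discs suffice.** Rescale the metric by $1/\delta$. By (2), the maps $g_\omega$ are then uniformly bounded in every $C^k$. By the Hadamard–Perron theorem, so are their local strong unstable leaves. The conditional densities of a $u$-state $\nu$ have uniformly Lipschitz logarithms in the rescaled metric. So, up to $o(1)$ in total variation, $\nu$ is a mixture of normalized volumes on unstable balls of original radius $\delta^2$.

The function $\Phi(g_\omega^{3t}\,\cdot\,,\omega)$ is $\delta^{-k}$-Lipschitz for some $k$ independent of $\Delta$. Replace each of these balls by the graph of a Taylor polynomial of sufficiently high fixed degree, and round its coefficients. We obtain a family $\mathcal F$ of $\Delta^{-O(1)}$ $u$-discs, *independent of $\omega$*. Each ball is carried to a member of $\mathcal F$ by a map that has Jacobian $1+o(1)$ and moves points by at most $\delta^{k+1}$.

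Since $\nu$ is invariant, it suffices to find $\omega$ such that
$$\Big|\frac1{\operatorname{vol}D}\int_D\Phi(g_\omega^{3t}x,\omega)\,dx\Big|\le C\kappa+o(1)\qquad\text{for all }D\in\mathcal F.\tag{6}$$

**Step 2: decomposition into spread measures.** Partition $M$ into the Voronoi cells of a maximal $\rho/2$-separated set. Discard the points of $D$ within $2\delta^3$ of its boundary; their proportion is $o(1)$.

For any other $x\in D$, define the *piece* of $x$ as the set of points in the intrinsic ball $B(g^tx,2\rho)\subset g^tD$ that lie in the same cell as $g^tx$. Pieces are equal or disjoint, and a full $r_0$-ball meets $O(\rho^{-u})$ of them.

Call $x$ *fat* if its piece has volume at least $\Delta^{1/10}\rho^u$. By Lemma 3.2(b), the proportion of other points is $O(\Delta^{1/20})$. For fat $x$, let $\pi_x$ be the normalized restriction of $g^t_*\operatorname{vol}_D$ to the piece. It is spread, by Lemma 3.2(a). Up to $o(1)$, the average in (6) is the average over $x$ of $\mathbf 1_{\{x\text{ fat}\}}Z_x$, where
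$$Z_x(\omega)=\int\Phi(g_\omega^{2t}y,\omega)\,d\pi_x(y).$$

**Step 3: concentration.** Fix $D$ and $x$. For $l=0,\dots,t-1$ in turn, reveal all sites consulted by points of $B(g^lx,4\rho)$. Let $J$ be the set of revealed sites. Their values determine $\pi_x$, the $4\rho$-ball carrying it, and whether $x$ is fat. Condition on these values and suppose that $x$ is fat. The remaining variables are independent and keep their original laws.

Let $c_j(\omega)$ be four times the $\pi_x$-measure of the points whose orbits consult $j$ up to time $2t+n$. Changing some variables does not affect an orbit that consults none of them. So these weights satisfy the inequality in (Q4).

We have $\sum_jc_j=O(|\log\Delta|)$, and (3) gives $\max_jc_j=O(\Delta^{1/4}|\log\Delta|)$. Thus $\sum_j c_j^2\le\Delta^{1/5}$, and
$$\mathbb P\big(|Z_x-\operatorname{median}Z_x|\ge\Delta^{1/20}\big)\le4\exp(-\Delta^{-1/10}/4).\tag{7}$$
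In particular, the median is within $o(1)$ of the mean.

**Step 4: the mean.** Keep the conditioning. Sample $y$ from $\pi_x$ and write $y_l=g^ly$. The points that consult $J$ lie in $O(t)$ balls of radius $C\rho$. By (4) and (5), outside an event of probability $o(1)$:

- none of $y_t,\dots,y_{2t+n}$ consults $J$;
- $\operatorname{dist}(y_i,y_l)\ge2\rho$ whenever $0\le i<l$ and $t\le l\le2t+n+4m$.

Suppose these hold, and that $y_i$ and $y_l$ consult a common site, where $i<l$ and $t\le l\le 2t+n$. Then $y_l$ is $O(\Delta)$-close to $f^e(y_i)$ for some $|e|\le4m$. The second property forces $l-i=e\le4m$.

Let $J'$ consist of $J$ and the sites consulted by $y_0,\dots,y_{2t-1}$. Obtain $\omega'$ from $\omega$ by resampling the variables in $J'$. Given $y$ and $\omega|_{J'}$, the point $z=y_{2t}$ is determined, and $\omega'$ has the original product law. Hence
$$\mathbb E\,\Psi(z,\omega')=\mathbb E\,\overline\Psi(z).$$

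If $m=0$, then outside the exceptional event the orbit of $z$ does not consult $J'$. So $\Psi(z,\omega)=\Psi(z,\omega')$.

If $m>0$, the same equality holds provided the boundedly many sites consulted by $y_{2t-4m},\dots,y_{2t-1}$ are off in both $\omega$ and $\omega'$. For $\omega'$ this fails with probability at most $C\kappa$. For $\omega$, outside the exceptional event, these sites are first consulted at times in $[2t-8m,2t)$. A coin consulted for the first time is independent of everything revealed before. So this too fails with probability at most $C\kappa+o(1)$.

In both cases $|\mathbb EZ_x|\le C\kappa+o(1)$.

**Step 5: choice of $\omega$.** By (7) and Fubini's theorem, the expected proportion of $x\in D$ that are fat and have $|Z_x|>C\kappa+o(1)$ is smaller than any power of $\Delta$. Sum over $\mathcal F$ and over the test functions. For some $\omega$ the sum is $o(1)$, which proves (6). ∎

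**Remark 3.3.** We always include a test function that equals $1$ when $\min_{i<l\le n}\operatorname{dist}(z_i,z_l)\le\rho$, and $0$ when this minimum is at least $2\rho$. This only requires increasing $A$. By (5) for $u$-states, a fresh orbit $z_0,\dots,z_n$ is then $\rho$-separated with probability at least $1-C\kappa-o(1)$.

## 4. Proof of Theorem B

Fix a sequence $(\phi_i)$ of Lipschitz functions dense in the unit ball of $C(M)$. Let $f\in\mathcal D^r$, and let $\mu$ and $F$ be as in the theorem. Let $V$ be a neighbourhood of $K=\operatorname{supp}\mu$ as in Lemma 2.1.

Choose smooth $f_k\to f$ in $C^r$. Apply Theorem 3.1 to $f_k$, with the noise model, $s=k+3$ and $n=\lfloor k^2|\log\Delta|\rfloor$. Use the test functions $\frac1n\sum_{l<n}\phi_i(z_l)$ for $i\le k$. Add a cutoff that equals $1$ if the orbit stays in a fixed smaller neighbourhood of $K$, and $0$ if it leaves $V$.

If $\Delta=\Delta_k$ is small enough, the resulting maps $g_k$ converge to $f$ in $C^r$. By (G4) they have $u$-states $\nu_k\to\mu$ whose supports converge to $K$. Therefore $\mu$ is the limit of the expected empirical measures of fresh orbits of length $n$. With probability tending to $1$, these orbits stay in $V$ and are $\rho$-separated.

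A $\rho$-separated orbit consults new sites at each step. So, up to $o(1)$ in total variation, a fresh orbit is the Markov chain obtained by resampling $\omega$ at every step.

At each step of this chain, the point lies in the core of an active site with conditional probability at least $2^{-N_d}$. With probability tending to $1$, this happens before time $\sqrt n$. At the first such time, the point is displaced uniformly in a cube of side $\Delta^s$, independently of the later maps.

Up to $o(1)$, the uniform measure on this cube is a mixture of normalized volumes on flat $F$-discs of radius $\sigma=\Delta^{s+1}$. Since $|\log\sigma|/n\to0$, Lemma 2.1 shows that $\mu$ is $F$-Gibbs. ∎

## 5. Changing exponents with waves

Waves are large in the $C^2$ topology, and their $C^1$ size does not tend to zero with $\Delta$. Nevertheless, the new $u$-states are close to old ones.

**Lemma 5.1.** *Fix a smooth $f$, a height bound $m$ and an amplitude $\varepsilon\le\varepsilon_0$. Consider a sequence of wave models, indexed by $k$ and defined for all small $\Delta$, with $\kappa\le\kappa_k\to0$. If $\Delta_k\to0$ fast enough, the $\omega$ in Theorem 3.1 can be chosen so that, in addition, every limit of $u$-states of the maps $g_\omega$ belongs to $G(f)$.*

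*Proof.* Take $n=\lfloor k|\log\Delta|\rfloor$ and add the test functions $\frac1n\sum_{l<n}\phi_i(z_l)$ for $i\le k$. A limit $\mu$ of $u$-states $\nu$ is $f$-invariant. It is also the limit of the expected empirical measures of fresh orbits.

Write $h_j^\theta=h_{j,m_j}\circ\dots\circ h_{j,0}$ and $\Xi=(\xi_1,\xi_2,\xi_3)$. An orbit that enters an active tower at $z\in B_j$ leaves it at $f^{m_j+1}(h_j^\theta z)$. Define
$$\tilde h^\theta_j(z)=h_j^{\theta-\Xi z/\delta}(z).$$
Then $\tilde h_j^\theta(z)=z+\delta w_{m_j+1}$, where $w_0=0$ and
$$w_{l+1}=w_l+b(z/\Delta+\Delta^2w_l)\,\psi(\xi_{i(l)}w_l+\theta_{i(l)})\,v_l.$$
Hence $\|\tilde h_j^\theta-\mathrm{id}\|_{C^2}=O(\delta/\Delta^2)=O(\Delta)$. Let $\tilde g_\omega$ equal $f\circ\tilde h_j^\theta$ on each active ball $B_j$, and $f$ elsewhere. Then $\tilde g_\omega\to f$ in $C^2$.

For fixed $z$, the points $h_j^\theta(z)$ and $\tilde h_j^\theta(z)$ have the same law, because $\theta$ is uniform. Condition on the coins. A fresh orbit and a random $\tilde g$-orbit can then be coupled so that they agree outside the active towers and stay $O(\delta)$-close inside them. The coupling fails only if the orbit starts above the base of an active tower, or enters the same active ball twice. By Remark 3.3, this has probability at most $C\kappa+o(1)$.

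By Step 1 of §3.3, the initial law $\nu$ is, up to $o(1)$, a mixture of volumes on unstable balls of radius $\delta^2$. Lemma 2.1 with $F=E^u$ gives $\mu\in G(f)$. ∎

### 5.1. Raising a centre exponent

**Proposition 5.2.** *Let $f\in\mathcal{PH}$. Suppose that $\Lambda(f,V)$ has dominated splittings of indices $p<p'$, where $p'=d$ is allowed. Put $\chi=L_{p'}-L_p$. For each neighbourhood $\mathcal U$ of $f$ there is $c>0$ such that, for every compact $V'\subset V$, there are $g_k\in\mathcal U$ with the following properties.*

1. *$g_k\to f$ in $C^0$, and in $C^1$ on compact sets disjoint from $\Lambda(f,V')$.*
2. *If $\nu_k\in G(g_k)$ converge along a subsequence to $\nu$, then $\nu\in G(f)$.*
3. *If these $\nu_k$ are supported in $V'$, then $\liminf\chi(g_k,\nu_k)\ge\chi(f,\nu)+c$ along that subsequence.*

*These properties persist if each $g_k$ is replaced by a sufficiently $C^1$-close map.*

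*Proof.* Let the splittings be $F\oplus E$ and $F'\oplus E'$, extended continuously. Choose smooth $f_k\to f$. We use waves for $f_k$ with $m=0$. Put $q_j=\frac12$ at sites within $1/k$ of $\Lambda(f,V')$, and $q_j=0$ elsewhere. Take $f_k$ close enough to $f$, and $\Delta$ small enough, that $\Lambda(g_\omega,V')$ lies within $1/2k$ of $\Lambda(f,V')$.

At each site choose unit vectors $e\in F$ and $e'\in F'\cap E$. Choose a covector $\xi$ of bounded norm with $\xi(e)=1$ and $\xi(e')=-1$. Put $v=\epsilon(e+e')$, with $\epsilon$ small and fixed.

Measure volume on a $p$-plane $w$ near $F$ by projecting to $F$ along $E$. The map $I+s\,v\otimes\xi$ multiplies this volume by $1+s\tau$. Here $\tau=\xi(\pi_wv)$, and $\pi_w$ is the projection to $w$ along $E$. For a $p'$-plane $w'$ near $F'$, the corresponding factor is $1+s\tau'$.

If $w=F$ and $w'=F'$, then $\tau=\epsilon$ and $\tau'=0$. So we can fix invariant cones in which $|\tau-\epsilon|$ and $|\tau'|$ are at most $\epsilon/10$. Then take $\epsilon$ so small that $g_\omega$ preserves these cones and lies in $\mathcal U$.

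Follow such a pair of planes along a $\rho$-separated fresh orbit of fixed length $T$ that starts in $\Lambda(g_\omega,V')$. At each step $s=b\psi'$ in an active ball, and $s=0$ elsewhere. Given the past and the coins, $s$ has mean zero. Given the past, $\mathbb Es^2\ge2^{-N_d-1}$. Therefore
$$\mathbb E\big[\log(1+s\tau')-\log(1+s\tau)\big]=\tfrac12\mathbb E\big[s^2(\tau^2-\tau'^2)\big]+O(\epsilon^3)\ge2c,$$
where $c=2^{-N_d-4}\epsilon^2$.

Put $\Psi_g=\frac1T\log\big(\|\wedge^{p'}Dg^T\|/\|\wedge^pDg^T\|\big)$. By domination, these norms agree with the volume growth of our planes up to bounded factors. So on such orbits the expectation of $\Psi_{g_\omega}$ is at least $\Psi_f+2c-O(1/T)-o(1)$. Also $\int\Psi_g\,d\nu=\chi(g,\nu)+O(1/T)$ for invariant measures on $\Lambda(g,V')$.

Fix $T$ large and apply Theorem 3.1 to a constant multiple of $\Psi_{g_\omega}$. This gives (3). Lemma 5.1 for each $f_k$, together with (G1), gives (2). Property (1) holds by construction. Persistence follows from (G1) and the continuity of $\chi$ under domination. ∎

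### 5.2. Exchanging directions

**Lemma 5.3.** *For $0<\varepsilon<\frac12$ there is $m_0$ with the following property. Suppose that a site has height $n\ge m_0$ and*
$$\sigma_p(Df^n(x_j))<e^{\varepsilon^2n/2}\,\sigma_{p+1}(Df^n(x_j)).\tag{8}$$
*Let $\Pi,\Pi'\subset T_{x_j}M$ be subspaces of dimensions $p$ and $d-p$. Then there are wave data of amplitude $\varepsilon$ and a matrix $R$ such that $R\Pi\cap\Pi'\ne0$, and such that $Dh_j^\theta(z)=R$ with probability at least $\frac18$ for each $z$ in the core. The data and $R$ are bounded in terms of $n$, $\varepsilon$ and $\|Df^{\pm1}\|$.*

*Proof.* Intersect the annihilators of $\Pi$ and $\Pi'$ with singular subspaces of dimensions $p+1$ and $d-p+1$, respectively. This gives unit covectors $\alpha\in\Pi^\perp$ and $\beta\in\Pi'^\perp$ with $|\alpha|_n\le1/\sigma_{p+1}$ and $|\beta|_n\ge1/\sigma_p$. Thus $|\alpha|_n\le e^{\varepsilon^2n/2}|\beta|_n$.

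We construct $R=R_n\cdots R_0$, with $R_l=I-v_l\otimes\xi_{i(l)}$, such that $\beta\circ R\in\mathbb R\alpha$. Then $\beta$ annihilates both $R\Pi$ and $\Pi'$, so these subspaces intersect nontrivially. Note that a single factor $R_l$ can send a given covector $\zeta$ to any $\zeta-\xi$ with $|\xi|_l\le\varepsilon|\zeta|_l$.

If for some $l$ the distance from $\beta$ to $\mathbb R\alpha$ in the norm $|\cdot|_l$ is at most $\varepsilon|\beta|_l$, one factor suffices. Otherwise, for each $l$ there is $\hat v_l$ with
$$\beta(\hat v_l)=1,\qquad\alpha(\hat v_l)=0,\qquad|\hat v_l|_l\,|\beta|_l\le1/\varepsilon.$$
We then use three stages, each with its own label.

- $R_n$ sends $\beta$ to $\beta+\tau\alpha$, where $\tau=\varepsilon e^{-\varepsilon^2n/2}$.
- For $0<l<n$, take $v_l=\varepsilon^2\hat v_l$ and the covector $\beta$. These factors lead to $(1-\varepsilon^2)^{n-1}\beta+\tau\alpha$.
- $R_0$ removes the $\beta$ term. This is allowed if $m_0$ is large.

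The derivative equals $R$ if every argument of $\psi$ lies in $[-\frac14,\frac14]$ modulo $1$. At the start of each stage this has conditional probability $\frac12$. During the middle stage the argument evolves by $\vartheta\mapsto\vartheta+\varepsilon^2\psi(\vartheta)$, which preserves that interval. ∎

We use this with a linear estimate from [BV]. Let $X,Y$ be invertible matrices. Let $\Pi$ be the image under $X$ of its $p$ most expanded singular directions, and let $\Pi'$ be spanned by the $d-p$ least expanded singular directions of $Y$. Put $s(X)=(\|\wedge^{p-1}X\|\,\|\wedge^{p+1}X\|)^{1/2}$. If $R\Pi\cap\Pi'\ne0$, then
$$\|\wedge^p(YRX)\|\le\|\wedge^pR\|\,\big(\|\wedge^pY\|\,s(X)+s(Y)\,\|\wedge^pX\|\big).\tag{9}$$
To see this, split $\wedge^pX$ and $\wedge^pY$ into their leading rank-one parts and remainders. The remainders have norms at most $s(X)$ and $s(Y)$. The term containing both leading parts vanishes.

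## 6. Proof of Theorem A

For an ergodic $u$-state $\mu$, let $I(\mu)$ consist of $d$ and all indices $p\ge u$ of dominated splittings over its support.

- Call $\mu$ *regular* if $\lambda_p>0>\lambda_{p+1}$ for some $p\in I(\mu)$ with $p<d$.
- Call $\mu$ *isolated* if it is regular, its support is a quasi-attractor, and $G(f,\overline W)=\{\mu\}$ for some trapping neighbourhood $W$ of the support.

We will show that generically every ergodic $u$-state is isolated. We repeatedly use that an ergodic measure giving positive mass to a trapping set is supported in it.

Let $\mathcal R_0$ be the residual set of maps in $\mathcal D^1$ that satisfy (Q1). Note that $\mathcal D^\infty$ is $C^1$-dense in $\mathcal{PH}$.

**Lemma 6.1.** *Let $f\in\mathcal R_0$, and let $\mu$ be regular with support $Q$.*

*(a) There are neighbourhoods $V$ of $Q$ and $\mathcal N$ of $\mu$ such that $\mu$ is the only ergodic element of $G(f,V)\cap\mathcal N$.*

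*(b) $Q=\overline{W^u(P)}$ for some periodic orbit $P$. It is a quasi-attractor and a homoclinic class.*

*(c) $Q$ carries no other regular $u$-state.*

*Proof.* Apply §2.2 to the hyperbolic splitting of $\mu$. By (P2) there are $H$, $V$ and $\mathcal N$ such that, for $g$ near $f$, every $g$-invariant measure in $\mathcal N$ supported in $\Lambda(g,V)$ gives mass more than $0.9$ to $\mathcal B_H^s\cap\mathcal B^u_H$.

Shrink $\mathcal N$ so that its Prokhorov diameter is less than $\min(r_H,\frac12)$. Any two such measures then have typical points in this block at distance less than $r_H$. By (P1), the unstable manifold of each point crosses the stable manifold of the other.

For $g\in\mathcal D^r$ with $r\ge2$, Theorem B and (H) show that $G(g,V)\cap\mathcal N$ has at most one ergodic element $\mu_g$. Letting $g\to f$ and using (G4) proves (a). It also shows that $\mu_g\to\mu$ and $\operatorname{supp}\mu_g\to Q$.

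By (Q2), there is a periodic orbit $P$ in the interior of $V$ whose measure lies in the interior of $\mathcal N$. The crossing property applies to its continuation $P_g$ and to $\mu_g$. By the inclination lemma, $W^u(P_g)\subset\operatorname{supp}\mu_g$. Hence $W^u(P)\subset Q$. Conversely, $\mu$ gives positive mass to every trapping neighbourhood of $\overline{W^u(P)}$, so it is supported in each of them. With (Q1), this proves (b).

Let $\mu'$ be a regular $u$-state on $Q$, with associated periodic orbit $P'\subset Q$. Exchanging the two measures if necessary, (Q1) gives a transverse intersection of $W^u(P')$ with $W^s(P)$. It persists for $g\in\mathcal D^\infty$ near $f$. By the inclination lemma, a typical unstable manifold of $\mu'_g$ crosses a typical stable manifold of $\mu_g$. So $\mu'_g=\mu_g$ by (H), and $\mu'=\mu$. ∎

We now use descending induction on the set
$$I=\{u=p_0<p_1<\dots<p_h=d\}.$$
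Assume that, generically, every ergodic $u-$state with $I(\nu)\supsetneq I$ is isolated. This is vacuous when $I=\{u,\dots,d\}$. We prove the same statement for $I(\nu)=I$ in three steps.

For any set $\mathcal A$ of maps, $\mathcal A\setminus\operatorname{int}\overline{\mathcal A}$ is nowhere dense. So for any countable family of sets $\mathcal A$:

**(B)** If a generic $f$ belongs to $\mathcal A$, then $\mathcal A$ is dense in a neighbourhood of $f$.

### Step 1. Gaps between exponents are dominated

**Claim.** *For generic $f$, if $\nu$ is an ergodic $u$-state with $I(\nu)=I$, and $p>u$ is not in $I$, then $\lambda_p(\nu)=\lambda_{p+1}(\nu)$.*

Suppose that $\gamma=\lambda_p(\nu)-\lambda_{p+1}(\nu)>0$. Put $\ell_q=L_q(f,\nu)$ and $\eta=\gamma/(10^6N_d)$.

There are a Lipschitz function $\zeta>0$ with $\int\zeta\,d\nu<\eta$, and a neighbourhood $\mathcal U$ of $f$, such that
$$\log\|\wedge^qDg^n(z)\|\le n\ell_q+\sum_{l<n}\zeta(g^lz)+C\tag{10}$$
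for all $g\in\mathcal U$ and all $z,n,q$. Indeed, by Kingman's theorem we may take $\zeta$ slightly larger than $\sum_q(\frac1{n_0}\log\|\wedge^qDf^{n_0}\|-\ell_q)_+$, with $n_0$ large.

Choose a neighbourhood $V\in\mathcal V$ of $\operatorname{supp}\nu$ such that $\Lambda(f,V)$ has all the splittings in $I$. Apply (B), using a countable base of measures and rational lower bounds for $L_p$. After shrinking $\mathcal U$, a dense set of $g\in\mathcal U$ have an ergodic $\nu_g\in G(g,V)$ with
$$p\notin I(\nu_g),\qquad L_p(g,\nu_g)-\int\zeta\,d\nu_g>\ell_p-2\eta.\tag{11}$$
We will contradict this. Fix an amplitude $\varepsilon$ so small that the perturbations below stay in $\mathcal U$.

*Where to perturb.* Let $O$ be the open set of points where (8) holds for some $n\ge m_0$. If an ergodic $\mu\in G(f,V)$ has $\mu(O)=0$, then $p\in I(\mu)$ by (Q3). By induction, $\mu$ is isolated. So its support has a trapping neighbourhood on which the splitting of index $p$ persists.

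Every element of $G(f,V)$ therefore gives full mass to the union of these neighbourhoods and $\bigcup_{n\ge0} f^{-n}O$. By compactness, we can find a finite union $W_*$ of the neighbourhoods, an open set $O'$ with $\overline{O'}\subset O$, and an integer $n_1$, such that with $V'=V\setminus W_*$,
$$\mu\Big(\bigcup_{n<n_1}f^{-n}O'\Big)>0.9\qquad\text{for all }\mu\in G(f,V').\tag{12}$$
Since $\Lambda(f,V')$ misses $\overline{W_*}$, we may assume that $\overline{O'}$ does too.

Choose a continuous function $0\le w\le1$ that equals $1$ near $\overline{O'}$ and has compact support in $O\setminus\overline{W_*}$. On this support, (8) holds with $n$ bounded by some $m$. All these properties are open, so from now on we replace $f$ by a nearby smooth map.

*The coins.* Let $k$ be large and $N=k^2$. Define $q^0=0$ and
$$q^{i+1}=q^i+\frac wN\Big(1-\sum_{|l|\le N}q^i\circ f^l\Big)_+,\qquad q=q^k.$$
Then $q\le1/k$. The sum of $q$ over $N$ consecutive iterates is at most $2$: a stage can increase this sum only when it is below $1$, and then by at most $1$.

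If $w(x)=1$, then either $\sum_{|l|\le N}q(f^lx)\ge\frac12$ or $q(x)\ge1/2k$. So if the orbit of $z$ visits $\{w=1\}$ at least $k$ times during $[2N,3N)$, then
$$\sum_{N\le l<4N}q(f^lz)\ge\tfrac12.\tag{13}$$

Set $q_j=q(x_j)/(100N_d)$. At each site with $q_j>0$, choose a height satisfying (8). Use the waves of Lemma 5.3, with $\Pi$ and $\Pi'$ defined as in (9) from
$$X=Df^N(f^{-N}x_j),\qquad Y=Df^N(x_j).$$

*The expected drop.* Call $z$ *good* if it satisfies (13) and its first $5N$ iterates under $f$ are $\rho$-separated. For good $z$ and $l\in[N,4N)$, choose a site $j$ whose core contains $f^lz$. Consider the event that:

- $j$ is on;
- every other site within $4\Delta$ of $z,\dots,f^{5N-1}z$ is off;
- every other site whose tower contains $z$ or meets the tower of $j$ is off;
- $Dh_j^\theta(f^lz)=R$.

Its probability is at least $\frac18q_j(1-0.1-C/k-o(1))\ge q_j/10$. These events are disjoint for different $l$. By (13), their union has probability at least $1/(3000N_d)$.

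On such an event, the orbit meets exactly one active tower. Its derivative over the time interval $[l-N,l+N)$ is $YRX+o(1)$. Use (9), (10) and the identity $\ell_{p-1}+\ell_{p+1}=2\ell_p-\gamma$. They show that the function
$$\Psi=\frac1{5N}\Big(\log\|\wedge^pDg_\omega^{5N}(z)\|-\sum_{i<5N}\zeta(z_i)\Big)-\ell_p$$
is at most $-\gamma/10+C/N$ on these events. By (10), it is always at most $C/N$. It is bounded independently of $k$, and $C$ does not depend on $k$.

*Conclusion.* Apply Theorem 3.1 and Lemma 5.1, with $k$ large and then $\Delta$ small. Let $g=g_\omega$ and $\nu'\in G(g,V')$. Since $\nu'$ is close to $G(f,V')$, it satisfies (12). By Markov's inequality, a set of $\nu'$-measure at least $0.8$ spends at least half of $[2N,3N)$ in the set appearing in (12). Together with (5), this shows that the good points have $\nu'$-measure at least $\frac34$. Hence
$$L_p(g,\nu')-\int\zeta\,d\nu'-\ell_p\le\int\Psi\,d\nu'\le-\frac{\gamma}{10^5N_d}<-2\eta.$$
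By upper semicontinuity, the left side stays below $-2\eta$ for all maps near $g$ and all their $u$-states in $V'$.

We did not perturb on $\overline{W_*}$. So for these maps, an ergodic $u$-state in $V$ with no splitting of index $p$ must be supported in $V'$. This contradicts (11) and proves the claim.

Put $\chi_i=L_{p_i}-L_{p_{i-1}}$. A $u$-state has positive entropy, so Ruelle's inequality for $f^{-1}$ gives it a negative exponent. By the claim, an ergodic $u$-state with $I(\nu)=I$ is therefore either regular or has $\chi_i=0$ for exactly one $i$. In the second case we call it *neutral of type $i$*.

### Step 2. Regular states with $I(\mu)=I$ are isolated

Let $f$ be generic, and let $\mu$ be regular with $I(\mu)=I$. Write $Q=\overline{W^u(P)}$ for its support and $F\oplus E$ for its hyperbolic splitting. By Lemma 6.1(c) and the induction hypothesis, every other ergodic $u$-state on $Q$ is neutral.

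Suppose there is one, and let $i$ be the least type that occurs. Then every ergodic $u$-state on $Q$ other than $\mu$ satisfies
$$\chi_i\ge0\quad\text{and}\quad\lambda_{p_{i-1}}>0.\tag{14}$$

Fix a small neighbourhood $V\in\mathcal V$ of $Q$. Countably many local continuations account for all hyperbolic periodic orbits. So by (B), in every small neighbourhood $\mathcal U$ of $f$, a dense set of $g\in\mathcal R_0$ have an ergodic $u$-state with $\chi_i=0$ supported in $V\cap\overline{W^u(P_g)}$.

Apply Proposition 5.2 to $\chi_i$, with $V'=V$, and take the $g_k$ in this dense set. Let $\nu_k$ be the corresponding $u$-states. We have $g_k\to f$ in $C^0$ and $P_{g_k}\to P$. So the supports of the $\nu_k$ eventually lie in any given trapping neighbourhood of $Q$.

By (G4), we may perturb slightly and assume that $g_k\in\mathcal D^\infty$, that $\nu_k$ is ergodic, and that $\chi_i(g_k,\nu_k)\to0$. Passing to a subsequence,
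$$\nu_k\to\nu\in G(f,Q),\qquad\chi_i(f,\nu)\le-c.$$
If $\chi_i(f,\mu)>0$, this contradicts (14). So $\chi_i(f,\mu)<0$, and (14) gives $\nu\ge\tau\mu$ for some $\tau>0$.

Now $\dim F\le p_{i-1}$, so every $u$-state on $Q$ has positive exponents on $F$. By compactness and subadditivity, there are $N$ and $a$ such that $\int\varphi^u<-3a$ on all of $G(f,Q)$ and $\int\varphi^s\,d\mu<-3a$. These constants depend only on $f$ and $Q$. We may therefore choose $V$ and $\mathcal U$ above so small that (P1) and Lemma 6.1(a) apply.

By Lemma 6.1(a) and the remark before (G4), $\mu$ has a closed neighbourhood $\mathcal N'$ such that every element of $G(f,V)\cap\mathcal N'$ is at least $\mu/2$. By (G4) and (P2), we may also assume that every $g\in\mathcal U$ has an ergodic $u$-state in $G(g,V)\cap\mathcal N'$ that gives mass more than $0.9$ to $\mathcal B^s_H(g)$, for a fixed $H$, and has positive exponents on $F$.

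Let $\mu_k$ be this state for $g_k$. By Proposition 5.2(2), a subsequence converges to an element of $G(f,V)\cap\mathcal N'$, hence to some $\mu'\ge\mu/2$.

By (P2), we can increase $H$ so that $\nu_k(\mathcal B^u_H(g_k))>1-\tau/10$ for large $k$. Let $X_k$ be the closure of the $\mu_k$-typical points of $\mathcal B^s_H(g_k)$. Let $Y_k$ be the closure of the $\nu_k$-typical points of $\mathcal B^u_H(g_k)$. Pass to Hausdorff limits $X$ and $Y$. Then $\mu'(X)\ge0.9$ and $\nu(Y)\ge1-\tau/10$, so
$$\mu(X)\ge0.8,\qquad\mu(Y)\ge0.9.$$
Thus $X\cap Y\ne\emptyset$, and $\operatorname{dist}(X_k,Y_k)\to0$.

Both $\mu_k$ and $\nu_k$ are $F$-Gibbs, by Theorem B. So (P1) and (H) give $\mu_k=\nu_k$ for large $k$. But the exponents of $\mu_k$ on $E$ are at most $-a/2$, whereas $\chi_i(g_k,\nu_k)\to0$. This is a contradiction.

Hence $G(f,Q)=\{\mu\}$. For a small trapping neighbourhood $W$ of $Q$, all of $G(f,\overline W)$ is then close to $\mu$. Lemma 6.1(a) shows that $\mu$ is isolated.

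### Step 3. Generically there are no neutral states

We use induction on the type $i$, so assume that generically there are no neutral states of smaller type. Fix $V\in\mathcal V$, and consider the open set of maps $g$ for which $\Lambda(g,V)$ has all the splittings in $I$. It suffices to show that, within this open set, the maps having an ergodic $\nu\in G(g,V)$ with $\chi_i=0$ are nowhere dense.

Take a generic $f$ in this open set, a neighbourhood $\mathcal U$ of $f$, and the constant $c$ of Proposition 5.2.

Every ergodic $\mu\in G(f,V)$ with $\chi_i<0$ is isolated. If $I(\mu)\supsetneq I$, this is the outer induction hypothesis. If $I(\mu)=I$, then $\mu$ cannot be neutral of type $\ge i$, so it is regular and Step 2 applies.

The set $\{\nu\in G(f,V):\chi_i\le-c/2\}$ is compact. Each of its elements gives positive mass to an isolating trapping neighbourhood of such a $\mu$. So finitely many of these neighbourhoods $W$ suffice. Remove them from $V$ to obtain $V'$. Then $\chi_i>-c/2$ on $G(f,V')$.

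Take $g_k$ from Proposition 5.2. For large $k$, we have $\chi_i>0$ on $G(g_k,V')$. On each removed neighbourhood $\overline W$, the maps $g_k$ converge to $f$ in $C^1$, and their $u$-states converge to the isolated state of $f$. So $\chi_i<0$ on $G(g_k,V\cap\overline W)$.

Both conclusions persist near $g_k$. Every ergodic $u$-state in $V$ is supported in $V'$ or in one of the $W$. We have therefore found a nonempty open subset of $\mathcal U$ in which no ergodic $u$-state in $V$ has $\chi_i=0$. This completes both inductions.

### End of the proof

For generic $f$, every ergodic $u$-state is isolated. The open sets $\{\nu:\nu(W)>0\}$, with $W$ ranging over isolating trapping neighbourhoods, cover the compact set $G(f)$. Finitely many $W_1,\dots,W_s$ suffice, and their states $\mu_1,\dots,\mu_s$ are all the ergodic $u$-states. Their supports are distinct quasi-attractors, hence disjoint. This proves finiteness and (1).

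Each $Q_i$ has a basis of trapping neighbourhoods, so it contains the strong unstable leaves of its points. By (G2), almost every point of such a leaf equidistributes to $\mu_i$. With Lemma 6.1(b), this proves (2).

For almost every $x\in U$, all limits of $e_n(x)$ are $u$-states. So the orbit enters some $W_i$ and stays there, and then $e_n(x)\to\mu_i$. In particular, the basin of $\mu_i$ contains almost all of a neighbourhood of $Q_i$. The orbit enters every trapping neighbourhood of $Q_i$, so $\omega(x)=Q_i$. This proves (3).

It follows that the Milnor and statistical attractors equal $\bigcup_i Q_i$. By dominated convergence, $\int_Ue_n(x)\,dx$ tends to a combination of all the $\mu_i$ with positive coefficients. So the minimal attractor is the same set. A finite union of quasi-attractors is Lyapunov stable. This proves (4). ∎

**Proof of Corollary C.** Let $f$ be generic. Choose each $W_i$ inside the neighbourhood $V$ that Lemma 6.1 gives for $\mu_i$. By (G1), for $g$ close to $f$, every ergodic $u$-state is supported in some $W_i$ and is close to $\mu_i$. By (P2), it is hyperbolic.

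If also $g\in\mathcal D^r$ with $r\ge2$, the proof of Lemma 6.1 shows that each $W_i$ carries exactly one $u$-state. This state is SRB by Theorem B. By (G2), the basins of these states cover almost all of $U$. Let $\mathcal O$ be the union of these neighbourhoods of generic maps. ∎
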